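\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\bt}{\mathbf t}
\newcommand{\ve}{\varepsilon}

\begin{document}

\title[Coarse and uniform embeddings into $\ell^q$]{Coarse and Uniform Embeddings into $\ell^q$:\\ from Mixed-Norm Spaces to $L^p$ and its Subspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for $2<p<\infty$, the space $L^p$ embeds neither coarsely nor uniformly into $\ell^p$, or into any other $\ell^q$ with $q<\infty$. The results fall into three parts.

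In Part I, we show that $\ell^p(\ell^r)$ has no coarse or uniform embedding into $\ell^q(\ell^s)$ when $2\le s\le q<\infty$ and $p/r>q/s$. The strict inequality cannot be relaxed. The proof combines a Bernoulli--Rademacher randomization with Ramsey's theorem.

In Part II, we deduce that $L^p$ embeds coarsely or uniformly into $\ell^q$, where $1\le p,q<\infty$, if and only if $p\le2$. This settles the open range $2<p\le q$ and completes the description of coarse and uniform embeddability among these classical spaces.

In Part III, we determine the subspaces of $L^p$, $p>2$, that embed coarsely or uniformly into $\ell^q$. For $q\ge p$, they are exactly those which are linearly isomorphic to a subspace of $\ell^p\oplus\ell^2$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background on coarse and uniform embeddings}
Uniform embeddings retain the small-scale structure of a metric space, and coarse embeddings retain its large-scale structure. The former have been studied in Banach space theory since Enflo's solution of Smirnov's problem \cite{En}. The latter were introduced by Gromov \cite{Gr} and became prominent through Yu's work on the coarse Baum--Connes conjecture \cite{Yu}. Both are expressed by two moduli.

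\begin{definition}
For a map $f\colon X\to Y$ between Banach spaces and $t>0$, put
\[
\omega_f(t):=\sup_{\|x-y\|\le t}\|f(x)-f(y)\|,\qquad
\rho_f(t):=\inf_{\|x-y\|\ge t}\|f(x)-f(y)\|.
\]
The map $f$ is a coarse embedding if $\omega_f(t)<\infty$ for all $t$ and $\rho_f(t)\to\infty$ as $t\to\infty$. It is a uniform embedding if $\rho_f(t)>0$ for all $t$ and $\omega_f(t)\to0$ as $t\to0$.
\end{definition}

The Banach spaces that embed into a Hilbert space were characterized by Aharoni--Maurey--Mityagin \cite{AMM} in the uniform category, and by Randrianarivony \cite{Ra}, after Johnson--Randrianarivony \cite{JR}, in the coarse category. For other targets, the main obstructions are the metric cotype of Mendel--Naor \cite{MN08}, which concerns finite subsets, and concentration on infinite Hamming graphs, which goes back to Kalton--Randrianarivony \cite{KR} (see also \cite{BLS}). Neither has been able to decide whether $L^p:=L^p[0,1]$ embeds into $\ell^p$ for $p>2$. We answer this question by making the two mechanisms act together.

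\subsection{Part I: Mixed-norm spaces}
A result of Albiac--Baudier \cite{AB} shows that $\ell^r$ embeds coarsely and uniformly into $\ell^q$ whenever $r\le q$. Thus the two building blocks of $\ell^p(\ell^2)$, $p>2$, both embed into $\ell^p$. Our starting point is the following question.\smallskip

\textbf{Question 1:} {\it For $r<p$, does $\ell^p(\ell^r)$ embed coarsely or uniformly into some $\ell^q$, $q<\infty$?}\smallskip

The answer is negative. More generally, the quotient of the outer and inner exponents cannot decrease under an embedding.

\begin{theorem}\label{main1}
Let $1\le p,r<\infty$ and $2\le s\le q<\infty$ satisfy
\begin{equation}\label{ratio}
\frac pr>\frac qs .
\end{equation}
There is a constant $C$, depending only on $q$, such that every map $f\colon\ell^p(\ell^r)\to\ell^q(\ell^s)$ satisfies
\[
\rho_f(R)\le C\,\omega_f(t)\qquad\text{for all }R,t>0.
\]
In particular, $\ell^p(\ell^r)$ embeds neither coarsely nor uniformly into $\ell^q(\ell^s)$.
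\end{theorem}

Question 1 corresponds to $s=q$. Condition \eqref{ratio} is sharp: if $p/r=q/s$ and $p\le q$, then both kinds of embedding exist (Remark \ref{sharp}). The theorem also separates the spaces in this family.

\begin{coro}\label{cor1}
Let $2\le r\le p<\infty$ and $2\le s\le q<\infty$. If each of $\ell^p(\ell^r)$ and $\ell^q(\ell^s)$ embeds coarsely or uniformly into the other, then $p=q$ and $r=s$.
\end{coro}

\subsection{Part II: Lebesgue spaces}
Let $1\le p,q<\infty$. Mendel--Naor \cite{MN04,MN08} proved that $L^p$ embeds coarsely or uniformly into $L^q$ exactly when $p\le\max\{q,2\}$. Together with the work of Nowak \cite{No} and Albiac--Baudier \cite{AB}, this gives the same criterion for embeddings of $\ell^p$ into $L^q$ and into $\ell^q$. For the remaining pair, these results say that
\[
\begin{cases}
L^p\text{ embeds into }\ell^q, & \text{if } p\le 2,\\
L^p\text{ does not embed into }\ell^q, & \text{if } p>\max\{q,2\}.
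\end{cases}
\]
To the best of our knowledge, the following problem has remained open, even for $q=p$. See Baudier \cite{Ba} for a study of it.\smallskip

\textbf{Question 2:} {\it For $2<p\le q<\infty$, does $L^p$ embed coarsely or uniformly into $\ell^q$?}\smallskip

No invariant of finite subsets can give a negative answer for $q=p$. Indeed, even the locally finite subsets of $L^p$ admit bi-Lipschitz embeddings into $\ell^p$ \cite{Os}. The inequality of \cite{KR} shows that a coarse embedding would have to satisfy $\rho_f(R)\lesssim R^{2/q}$ for large $R$, but this does not exclude its existence. Theorem \ref{main1} leads to a full answer.

\begin{theorem}\label{main2}
For $1\le p,q<\infty$, the following are equivalent:
\begin{enumerate}
\item $L^p$ embeds coarsely into $\ell^q$;
\item $L^p$ embeds uniformly into $\ell^q$;
\item $p\le2$.
\end{enumerate}
\end{theorem}

Thus, for separable metric spaces, coarse embeddability into $L^p$ and into $\ell^p$ are the same property precisely when $p\le2$.

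\subsection{Part III: Subspaces of $L^p$}
Some subspaces of $L^p$, such as $\ell^p$ and $\ell^2$, do embed into $\ell^p$. This raises a finer question.\smallskip

\textbf{Question 3:} {\it For $2<p<\infty$, which subspaces of $L^p$ embed coarsely or uniformly into $\ell^q$?}\smallskip

Combining Theorem \ref{main1} with the dichotomy of Haydon--Odell--Schlumprecht \cite{HOS}, we find that the answer is given by a linear condition.

\begin{theorem}\label{main3}
Let $2<p<\infty$ and $1\le q<\infty$, and let $X$ be a closed subspace of $L^p$. The following are equivalent:
\begin{enumerate}
\item $X$ embeds coarsely into $\ell^q$;
\item $X$ embeds uniformly into $\ell^q$;
\item $X$ is linearly isomorphic to a subspace of
$\begin{cases}\ell^2,& \text{if } q<p,\\ \ell^p\oplus\ell^2,&\text{if } q\ge p.\end{cases}$
\end{enumerate}
\end{theorem}

\begin{remark}
Our results do not decide whether $L^p$ embeds coarsely into $\ell^p(\ell^2)$ for $p>2$. Nor do we claim a converse to Theorem \ref{main1} when $p/r<q/s$.
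\end{remark}

\subsection{Difficulties and Strategies}
We describe the proof for $f\colon\ell^p(\ell^2)\to\ell^q$, regarding the points of the domain as matrices. Consider a row made of $N$ orthogonal pieces of norm $N^{-1/p}$. Its norm $N^{1/2-1/p}$ is large. If moving one piece changed $f$ by only $O(N^{-1/q})$, the argument of \cite{KR} would show that moving all the pieces changes $f$ by $O(1)$. There are two difficulties.

\begin{itemize}
\item A coarse embedding has no regularity at small scales. Here we use a randomization of the kind used by Fan--He--Wang--Zeng \cite{FHWZ} in their solution of Garling's problem on $r$-summing diagonal operators. They test an operator on a vector whose coordinates carry independent Bernoulli selectors and Rademacher signs. By adjusting the selection probabilities, they make a weak hypothesis improve itself. Proposition \ref{smooth} also uses selectors and signs, with a single selection probability. We select about $N$ rows and move a bounded number of pieces in each, in a direction given by a random sign. The total displacement is $O(1)$, and averaging over the signs produces the desired bound $O(N^{-1/q})$. Smoothing followed by an estimate of the first Walsh level is also the mechanism behind metric cotype \cite{MN08}.

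\item This averaging needs many rows to be present at once. The other rows can push a part of $f(x)$ far out in $\ell^q$, where it may record the row under consideration. Ramsey's theorem gives no control over that part. To overcome this, we divide the columns into levels and hide the row in a random population of rows with the same levels. The populations shrink rapidly as the last occupied level increases. Proposition \ref{hide} shows that the part of $f(x)$ created by later levels is then too small to notice a typical member of the population. This inequality is a relative of the metric Kwapie\'n--Sch\"utt inequality of Naor--Schechtman \cite{NS}. A second application of Ramsey's theorem, now to the levels, handles the rest (Proposition \ref{window}).
\end{itemize}

The proof of Theorem \ref{main1} uses only Ramsey's theorem, the Riesz--Thorin theorem and the separation of convex sets.

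\subsection{Organization of the paper}
Section \ref{S2} fixes the notation and records elementary estimates and the known results used in the applications. Section \ref{S3} contains the three principles just mentioned. Theorem \ref{main1} and Corollary \ref{cor1} are proved in Section \ref{S4}, and Theorems \ref{main2} and \ref{main3} in Section \ref{S5}.

\section{Preliminaries}\label{S2}

\subsection{Notation}
Banach spaces are real, and $[n]:=\{1,\dots,n\}$. The space $\ell^p(\ell^r)$ consists of the matrices $x=(x_{i,a})_{i,a\in\mathbb N}$ with
\[
\|x\|:=\Big(\sum_i\Big(\sum_a|x_{i,a}|^r\Big)^{p/r}\Big)^{1/p}<\infty .
\]
We call $i$ the row index and write $u_{i,a}$ for the unit vectors. A coordinate projection is multiplication by the indicator of a subset of $\mathbb N\times\mathbb N$.

Until the end of Section \ref{S4}, we fix $2\le s\le q<\infty$ and put
\[
Y:=\ell^q(\ell^s).
\]
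All probability spaces $\Omega$ are finite, and $\|\cdot\|_q$ is the norm of $L^q(\Omega;Y)$. Projections of $Y$ act on this space pointwise. Cubes $\{-1,1\}^V$ carry the uniform measure. The letter $C$ stands for constants that depend only on $q$ and may vary between occurrences.

\subsection{Standard estimates}
If $Q_1,\dots,Q_m$ are coordinate projections of $Y$ onto disjoint sets and $G\in L^q(\Omega;Y)$, then
\begin{equation}\label{disjoint}
\Big(\sum_j\|Q_jG\|_q^q\Big)^{1/q}\le\Big\|\sum_jQ_jG\Big\|_q\le\Big(\sum_j\|Q_jG\|_q^s\Big)^{1/s}.
\end{equation}
Indeed, the $s$-th powers of the norms add up in each row. Since $q/s\ge1$, the left inequality follows from the superadditivity of $t\mapsto t^{q/s}$, and the right one from Minkowski's inequality.

Let $Z$ be a sum of independent $\{0,1\}$-valued random variables and let $\mu\ge\max\{1,\E Z\}$. Then $\E e^{Z/\mu}\le\exp(\mu(e^{1/\mu}-1))\le e^2$, so
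\begin{equation}\label{binom}
\E(1+Z/\mu)^{q+1}\le C.
\end{equation}

\begin{lemma}\label{bessel}
For every $h\colon\{-1,1\}^n\to Y$,
\[
\sum_{i=1}^n\big\|\E_\eta[\eta_ih(\eta)]\big\|^q\le\E_\eta\|h(\eta)\|^q .
\]
\end{lemma}
\begin{proof}
Write $h_i:=\E_\eta[\eta_ih]$. For scalar $h$, the inequalities of Bessel and Jensen give $\sum_i|h_i|^s\le(\E h^2)^{s/2}\le\E|h|^s$. Summing over coordinates, we get $\sum_i\|h_i\|^s\le\E\|h\|^s$ for $\ell^s$-valued $h$. For such $h$ it follows that $\sum_i\|h_i\|^q\le(\E\|h\|^s)^{q/s}\le\E\|h\|^q$. Now sum over the rows of $Y$.
\end{proof}

\subsection{Known embedding results}
The material of this subsection is not needed for Theorem \ref{main1}.

\begin{lemma}[\cite{AB}]\label{snow}
For $1\le a\le b<\infty$, there is a map $\psi\colon\ell^a\to\ell^b$ with $\psi(0)=0$ and
$\|\psi(x)-\psi(y)\|_b^b\simeq\|x-y\|_a^a$, the constants depending only on $a$ and $b$.
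\end{lemma}
\begin{proof}
We may assume $a<b$. For $t\in\mathbb R$, put $\psi_0(t):=\big(2^{ja/b}(\exp(\mathrm i2^{-j}t)-1)\big)_{j\in\mathbb Z}$. If $h:=|t-t'|>0$, then
\[
\|\psi_0(t)-\psi_0(t')\|_b^b=\sum_j2^{ja}|\exp(\mathrm i2^{-j}h)-1|^b\simeq h^a .
\]
For the upper bound, estimate the $j$-th term by $2^{ja}\min\{2,2^{-j}h\}^b$. For the lower bound, keep the term with $2^{j-1}<h\le2^j$. Apply $\psi_0$ to each coordinate, and separate real and imaginary parts.
\end{proof}

\begin{lemma}\label{known}
The following statements hold.
\begin{enumerate}
\item[(a)] If $1\le p\le2$ and $1\le q<\infty$, then $L^p$ embeds coarsely and embeds uniformly into $\ell^q$.
\item[(b)] If $2\le s\le q<p<\infty$, then $\ell^p$ embeds neither coarsely nor uniformly into $\ell^q(\ell^s)$.
\item[(c)] If $2<p<\infty$, a closed subspace of $L^p$ is either isomorphic to a Hilbert space or contains an isomorphic copy of $\ell^p$.
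\item[(d)] If $2<p<\infty$, a closed subspace of $L^p$ is either isomorphic to a subspace of $\ell^p\oplus\ell^2$ or contains an isomorphic copy of $\ell^p(\ell^2)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), $L^p$ with the metric $\|x-y\|^{p/2}$ is isometric to a subset of $\ell^2$ \cite{Sch}. The space $\ell^2$ embeds coarsely into $\ell^q$ by \cite{No}. It embeds uniformly into its own unit sphere \cite{AMM}, which is uniformly homeomorphic to the unit sphere of $\ell^q$ by the Mazur map \cite[Chapter 9]{BL}.

By \cite{MN08}, a Banach space that embeds coarsely or uniformly into a space of nontrivial type and cotype $q$ has cotype $q+\epsilon$ for all $\epsilon>0$. Since $\ell^q(\ell^s)$ has type $2$ and cotype $q$, this gives (b). Statement (c) is the theorem of Kadec--Pe\l czy\'nski \cite{KP}, and (d) is the main theorem of \cite{HOS}.
\end{proof}

\section{Three general principles}\label{S3}

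\subsection{A smoothing principle}
Let $\cT$ be a finite set with a probability measure $\pi$, and let $\Sigma$ be a finite probability space. For $\bt=(t_1,\dots,t_n)\in\cT^n$, let $\bt^{i,\tau}$ be obtained from $\bt$ by replacing $t_i$ with $\tau$. We equip
\[
\Omega:=[n]\times\cT^n\times\Sigma
\]
with the product of the uniform measure, of $\pi^{\otimes n}$, and of the measure of $\Sigma$. Given $\phi\colon\cT^n\times\Sigma\to Y$, define $\Phi_\tau\in L^q(\Omega;Y)$ by
\begin{equation}\label{Phi}
\Phi_\tau(i,\bt,\ve):=\phi(\bt^{i,\tau},\ve),\qquad\tau\in\cT.
\end{equation}

\begin{proposition}\label{smooth}
There is a constant $K$, depending only on $q$, with the following property. Let $\cE\subset\cT\times\cT$ be a nonempty symmetric set, and let $1\le M<n$ satisfy $n\pi(\tau)\ge M$ for all $\tau\in\cT$. Assume that
\begin{equation}\label{hyp}
\|\phi(\bt,\ve)-\phi(\bt',\ve)\|\le5(1+z/M)
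\end{equation}
whenever $t_i\ne t_i'$ for at most $z$ indices $i$, and $(t_i,t_i')\in\cE$ for each of them. Then there are $g_\tau\in L^q(\Omega;Y)$, $\tau\in\cT$, such that
\[
\|g_\tau-\Phi_\tau\|_q\le K\quad(\tau\in\cT),\qquad
\|g_\tau-g_\sigma\|_q\le KM^{-1/q}\quad((\tau,\sigma)\in\cE).
\]
\end{proposition}

\begin{proof}
Write the elements of $\cE$ as $e=(e^{-1},e^{1})$. We first obtain the second estimate on average with respect to an arbitrary probability measure $\nu$ on $\cE$.

Let $\bar\nu$ be the law of $e^\eta$, where $e$ has law $\nu$ and $\eta$ is an independent Rademacher variable. Since $n\pi\ge M\bar\nu$, the measure
\[
\pi':=\frac{n\pi-M\bar\nu}{n-M}
\]
is a probability on $\cT$. Take independent random variables $\varsigma_i,\eta_i,e_i,\sigma_i$, $i\in[n]$, and $\ve\in\Sigma$. Here $\varsigma_i$ is a Bernoulli variable with mean $M/n$, $\eta_i$ is a Rademacher variable, $e_i$ has law $\nu$, and $\sigma_i$ has law $\pi'$. Set
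\[
t_i:=\begin{cases}e_i^{\eta_i},&\text{if }\varsigma_i=1,\\ \sigma_i,&\text{if }\varsigma_i=0.\end{cases}
\]
Then $t_1,\dots,t_n$ are independent with law $\pi$. Put $W:=5(1+\sum_i\varsigma_i/M)$. By \eqref{binom}, $\E W^q\le K_0^q$ for a constant $K_0$ depending only on $q$.

Let $\E_\eta$ denote averaging over $\eta_1,\dots,\eta_n$ alone, and define
\[
h_i(\tau):=\E_\eta\,\phi(\bt^{i,\tau},\ve).
\]
A change of the signs $\eta$ affects only the selected entries of $\bt$, and moves each of them along $\cE$. Hence \eqref{hyp} gives
\begin{equation}\label{close}
\|h_i(\tau)-\phi(\bt^{i,\tau},\ve)\|\le W,\qquad
\|\phi(\bt,\ve)-\E_\eta\phi(\bt,\ve)\|\le W.
\end{equation}
Moreover,
\[
\E_\eta[\eta_i\phi(\bt,\ve)]=\tfrac12\varsigma_i\big(h_i(e_i^{1})-h_i(e_i^{-1})\big).
\]
Lemma \ref{bessel}, applied to $\phi-\E_\eta\phi$, therefore yields
\[
\sum_{i=1}^n\varsigma_i\|h_i(e_i^{1})-h_i(e_i^{-1})\|^q\le(2W)^q.
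\]
The random function $h_i$ is independent of $(\varsigma_i,e_i)$. Taking expectations, we get
\begin{equation}\label{avg}
\frac1n\sum_{i=1}^n\int_\cE\E\|h_i(e^{1})-h_i(e^{-1})\|^q\,d\nu(e)\le\frac{(2K_0)^q}{M}.
\end{equation}
Define $g^\nu_\tau(i,\bt,\ve):=\E[h_i(\tau)\mid\bt,\ve]$. By \eqref{close}, \eqref{avg} and Jensen's inequality,
\begin{equation}\label{gnu}
\max_\tau\|g_\tau^\nu-\Phi_\tau\|_q\le K_0,\qquad
\int_\cE\|g^\nu_{e^{1}}-g^\nu_{e^{-1}}\|_q^q\,d\nu(e)\le\frac{(2K_0)^q}{M}.
\end{equation}

It remains to remove $\nu$. Let $\mathcal K$ be the set of $w\in\mathbb R^\cE$ for which there is a family $(g_\tau)$ with
\[
\max_\tau\|g_\tau-\Phi_\tau\|_q\le K_0,\qquad \|g_{e^{1}}-g_{e^{-1}}\|_q^q\le w_e\quad(e\in\cE).
\]
This set is nonempty and convex. Suppose that it does not meet the open convex set $\mathcal U:=\{w:\max_ew_e<(4K_0)^q/M\}$. A separating functional is bounded above on $\mathcal U$, so its coefficients are nonnegative, and we may normalize it to a probability $\nu$. Then $\int w\,d\nu\ge(4K_0)^q/M$ for all $w\in\mathcal K$, which contradicts \eqref{gnu}. So $\mathcal K$ meets $\mathcal U$, and the proposition holds with $K:=4K_0$.
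\end{proof}

\subsection{A principle for large populations}
Let $V$ be a finite set, and let $\Gamma_{i,j}\subset V$, $i\in[z]$, $j\in[J]$, be pairwise disjoint. Put $\Gamma_i:=\bigcup_j\Gamma_{i,j}$. For $\ve\in\{-1,1\}^V$, let $\ve^{(i)}$ be obtained by reversing the signs indexed by $\Gamma_i$, and set
\[
D_i\Psi(\ve):=\Psi(\ve)-\Psi(\ve^{(i)}).
\]

\begin{proposition}\label{hide}
Let $\Psi\colon\{-1,1\}^V\to Y$ and $\alpha\ge0$. Assume that $\|\Psi(\ve)-\Psi(\ve')\|\le \alpha$ whenever $\ve$ and $\ve'$ agree outside a set of the form $\Gamma_{1,j_1}\cup\dots\cup\Gamma_{z,j_z}$. Then
\[
\sum_{i=1}^z\E\|D_i\Psi\|^q\le4^q\big(z\alpha^q+J\,\E\|\Psi\|^q\big).
\]
\end{proposition}

\begin{proof}
Let $\E_{i,j}$ be averaging over the signs indexed by $\Gamma_{i,j}$, and put
\[
A:=\prod_{i=1}^z\Big(\frac1J\sum_{j=1}^J\E_{i,j}\Big).
\]
By assumption, $\|\Psi-A\Psi\|\le\alpha$ pointwise, so $\|D_i(\Psi-A\Psi)\|\le2\alpha$. It is therefore enough to prove
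\begin{equation}\label{interp}
\sum_{i=1}^z\E\|D_iA\Psi\|^q\le2^qJ\,\E\|\Psi\|^q.
\end{equation}

Consider the linear operator $T\Psi:=(D_iA\Psi)_{i\in[z]}$, with counting measure on $[z]$. We allow complex scalars. For functions with values in any Banach space, $T$ has norm at most $2$ from $L^\infty$ to $L^\infty$.

For $S\subset V$, let $w_S(\ve):=\prod_{v\in S}\ve_v$, and let $m$ be the number of sets $\Gamma_i$ that meet $S$. Then $Aw_S=\lambda_Sw_S$, where $0\le\lambda_S\le(1-1/J)^m\le e^{-m/J}$. Also, $D_iw_S\in\{0,2w_S\}$, and $D_iw_S=0$ unless $\Gamma_i$ meets $S$. Since $4me^{-2m/J}\le J$, Parseval's identity shows that $T$ has norm at most $J^{1/2}$ from scalar $L^2$ to scalar $L^2$.

By the Riesz--Thorin theorem, $T$ has norm at most $2J^{1/s}$ on scalar $L^s$. Summing over coordinates gives the same bound on $L^s(\ell^s)$. The Riesz--Thorin theorem also holds for functions with values in a fixed Banach space \cite[Chapter 5]{BeL}. Interpolating between $L^s(\ell^s)$ and $L^\infty(\ell^s)$, we obtain the bound $2J^{1/q}$ on $L^q(\ell^s)$. Summation over the rows of $Y$ now gives \eqref{interp}.
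\end{proof}

\subsection{A Ramsey principle}
Let $[L]^{(N)}$ be the family of $N$-element subsets of $[L]$. Two distinct sets $\tau,\sigma\in[L]^{(N)}$ are called \emph{adjacent} if $|\tau\setminus\sigma|\le2$. The next statement is a finite variant of the concentration argument of \cite{KR}.

\begin{proposition}\label{window}
Let $N\ge2$ and $B,\delta>0$. There is an integer $L>N$, depending only on $N$, $B/\delta$ and $q$, with the following property. Let $Q_1,\dots,Q_L$ be coordinate projections of $Y$ onto disjoint sets, and write $Q_{[a,b]}:=\sum_{a\le l\le b}Q_l$. Let $\Omega$ be any finite probability space, and let $G_\tau\in L^q(\Omega;Y)$, $\tau\in[L]^{(N)}$, satisfy
\[
\|G_\tau\|_q\le B\ \text{ for all }\tau,\qquad\|G_\tau-G_\sigma\|_q\le\delta\ \text{ for adjacent }\tau,\sigma.
\]
Then $\|Q_{[\min\tau,\max\tau]}G_\tau\|_q\le2\delta N^{1/s}$ for some $\tau\in[L]^{(N)}$.
\end{proposition}

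\begin{proof}
Fix an integer $m>(B/\delta)^q$. Give $\tau=\{l_1<\dots<l_N\}$ the color
\[
\big\{j\in[N-1]:\ \|Q_{[l_j,l_{j+1}]}G_\tau\|_q>2\delta\big\}.
\]
There are at most $2^{N-1}$ colors. By the finite Ramsey theorem, if $L$ is large enough in terms of $N$ and $m$, there is $H\subset[L]$ with $N+2m$ elements whose $N$-element subsets all have the same color.

Suppose that this color contains some $j$. Choose $N$-element sets $\tau_1,\dots,\tau_m\subset H$ that have the same first $j-1$ elements and the same last $N-j-1$ elements, and whose two remaining elements are the endpoints of pairwise disjoint intervals $I_1,\dots,I_m$. These sets are pairwise adjacent. Hence, for every $b\in[m]$,
\[
\|Q_{I_b}G_{\tau_1}\|_q\ge\|Q_{I_b}G_{\tau_b}\|_q-\delta>\delta.
\]
The left inequality in \eqref{disjoint} gives $m\delta^q\le B^q$, a contradiction.

The common color is thus empty. Take any $N$-element set $\tau\subset H$ and split $[l_1,l_N]$ into $N-1$ disjoint intervals, the $j$-th of which is contained in $[l_j,l_{j+1}]$. The right inequality in \eqref{disjoint} gives the conclusion.
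\end{proof}

\section{Embeddings between mixed-norm spaces}\label{S4}

Assume \eqref{ratio}. In particular, $r<p$. Until the end of the proof of Theorem \ref{main1}, we fix a map $f\colon\ell^p(\ell^r)\to Y$ such that
\begin{equation}\label{lip}
\|f(x)-f(y)\|\le1+\|x-y\|\qquad\text{for all }x,y.
\end{equation}
We shall find arbitrarily distant points whose images are at distance at most $C$.

\subsection{Choice of the parameters}\label{param}
The parameters are chosen in the order listed. None of them depends on $f$.

First, for an integer $N\ge2$, put
\[
M:=\lceil N^{q/s}\rceil,\qquad\theta:=M^{-1/p},\qquad R:=N^{1/r}\theta.
\]
By \eqref{ratio}, $R\to\infty$ as $N\to\infty$. Fix any $N$ for which $R\ge1$.

Second, with the constant $K$ of Proposition \ref{smooth}, put
\[
\delta:=2KM^{-1/q},\qquad B:=1+2R+2K,
\]
and let $L$ be given by Proposition \ref{window}. The elements of $[L]$ are called \emph{levels}, and the elements of $\cT:=[L]^{(N)}$ are called \emph{classes}.

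Third, put $m_{L+1}:=M$. For $l=L,L-1,\dots,1$, choose a positive integer $m_l$ so large that
\begin{equation}\label{growth}
J_l\,(2^LR\,m_{l+1})^q\le m_l,\qquad\text{where }J_l:=\lceil R^rm_l^{r/p}\rceil.
\end{equation}
This is possible because $r<p$. Note that $m_1\ge\dots\ge m_L\ge M$.

Finally, set
\[
k:=J_1J_2\cdots J_L,\qquad n:=\sum_{\tau\in\cT}m_{\max\tau},\qquad\pi(\tau):=\frac{m_{\max\tau}}{n}.
\]
Then $\pi$ is a probability on $\cT$, $n>M$, and $n\pi(\tau)\ge M$ for every $\tau$.

\subsection{Test vectors}
Order $V:=[L]\times[n]\times[k]$ lexicographically, and call $l$ the level of $(l,i,j)\in V$. Put $\Sigma:=\{-1,1\}^V$. To each $v\in V$ we shall assign two positive integers $a(v,-1)<a(v,1)$, called positions, in such a way that
\begin{equation}\label{order}
a(v,1)<a(v',-1)\qquad\text{whenever }v<v'.
\end{equation}
For $\bt\in\cT^n$, $\ve\in\Sigma$ and $0\le l\le L$, define
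\[
x_l(\bt,\ve):=\frac{\theta}{k^{1/r}}\sum_{\substack{v=(l',i,j)\in V\\ l'\le l,\ l'\in t_i}}u_{i,\,a(v,\ve_v)},\qquad x(\bt,\ve):=x_L(\bt,\ve).
\]
Thus the $i$-th row of $x(\bt,\ve)$ consists of $N$ disjointly supported pieces of norm $\theta$, one for each level in $t_i$. Its norm is $R$. If signs are reversed at $b$ of the $Nk$ indices that occur in this row, then the row moves by
\begin{equation}\label{move}
(2b/k)^{1/r}\theta.
\end{equation}

\begin{lemma}\label{positions}
One can choose the positions, and finite-rank coordinate projections $P_0=0,P_1,\dots,P_L$ of $Y$ with increasing ranges, so that for all $l\in[L]$ and $\bt\in\cT^n$:
\begin{enumerate}
\item[(a)] $\|(I-P_l)f(x_l(\bt,\ve))\|\le1$ for all $\ve\in\Sigma$;
\item[(b)] $\|P_{l-1}f(x(\bt,\ve))-P_{l-1}f(x(\bt,\ve'))\|\le1$ whenever $\ve$ and $\ve'$ agree on all levels smaller than $l$.
\end{enumerate}
\end{lemma}

\begin{proof}
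Put $H_0:=\mathbb N$. Suppose that the positions of the levels smaller than $l$, the projection $P_{l-1}$, and an infinite set $H_{l-1}$ have been chosen. Let $V_l$ be the set of indices of level at least $l$.

Fix $\bt$ and the signs on the levels smaller than $l$. To each strictly increasing family $(b_v)_{v\in V_l}$ in $H_{l-1}$, associate the vector
\[
P_{l-1}f\Bigg(x_{l-1}(\bt,\ve)+\frac{\theta}{k^{1/r}}\sum_{\substack{v=(l',i,j)\in V_l\\ l'\in t_i}}u_{i,b_v}\Bigg).
\]
By \eqref{lip}, these vectors form a bounded subset of a finite-dimensional space. This subset is covered by finitely many sets of diameter at most $1$. There are only finitely many choices of $\bt$ and of the signs. By the infinite Ramsey theorem, there is an infinite set $H_l\subset H_{l-1}$ on whose increasing families each of these maps has oscillation at most $1$. We may assume that the elements of $H_l$ exceed all positions chosen so far.

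Choose the positions of level $l$ in $H_l$, respecting \eqref{order}. The finitely many points $x_l(\bt,\ve)$ are now determined, so we can choose $P_l$, with range containing that of $P_{l-1}$, for which (a) holds.

When the construction is complete, all positions of level at least $l$ lie in $H_l$. By \eqref{order}, the family $(a(v,\ve_v))_{v\in V_l}$ is increasing for every $\ve$. This gives (b).
\end{proof}

Fix such a choice and put $\phi(\bt,\ve):=f(x(\bt,\ve))$. Let $\Omega=[n]\times\cT^n\times\Sigma$ and $\Phi_\tau$ be as in \eqref{Phi}. Let $\ve^{(i)}$ be obtained from $\ve$ by reversing all signs indexed by $[L]\times\{i\}\times[k]$. The map $\iota(i,\bt,\ve):=(i,\bt,\ve^{(i)})$ preserves the measure of $\Omega$. Define
\[
\Delta_\tau:=\Phi_\tau-\Phi_\tau\circ\iota,\qquad\tau\in\cT.
\]
By \eqref{move}, each value of $\Delta_\tau$ has the form $f(x)-f(y)$ with $\|x-y\|=2^{1/r}R$. Consequently,
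\begin{equation}\label{twoside}
\rho_f(R)\le\|\Delta_\tau\|_q\le1+2R.
\end{equation}
We split $\Delta_\tau$ into the three parts cut out by $P_{\min\tau-1}$ and $P_{\max\tau}$.

\subsection{Estimates of the three parts}

\begin{lemma}\label{head}
For every $\tau\in\cT$, we have $\|P_{\min\tau-1}\Delta_\tau\|_q\le1$.
\end{lemma}
\begin{proof}
The vector $x(\bt^{i,\tau},\ve)$ does not depend on the signs of row $i$ at levels smaller than $\min\tau$. So we need only reverse the signs of that row at the remaining levels, and Lemma \ref{positions}(b) applies with $l=\min\tau$.
\end{proof}

\begin{lemma}\label{tail}
For every $\tau\in\cT$, we have $\|(I-P_{\max\tau})\Delta_\tau\|_q\le C$.
\end{lemma}
\begin{proof}
Put $l:=\max\tau$ and $\Psi_\bt(\ve):=(I-P_l)\phi(\bt,\ve)$. Replacing $t_i$ with $\tau$ has the same effect as conditioning on $t_i=\tau$. Since $n\pi(\tau)=m_l$, it follows that
\begin{equation}\label{palm}
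\|(I-P_l)\Delta_\tau\|_q^q=\frac1{m_l}\,\E_\bt\sum_{i:\,t_i=\tau}\E_\ve\|\Psi_\bt(\ve)-\Psi_\bt(\ve^{(i)})\|^q.
\end{equation}
Let
\[
Z:=\#\{i:t_i=\tau\},\qquad Z':=\#\{i:\max t_i>l\}.
\]
These are binomial variables with $\E Z=m_l$ and $\E Z'\le2^Lm_{l+1}$.

Fix $\bt$. The vector $x(\bt,\ve)-x_l(\bt,\ve)$ has $Z'$ nonzero rows, each of norm at most $R$. By \eqref{lip} and Lemma \ref{positions}(a),
\begin{equation}\label{amp}
\|\Psi_\bt(\ve)\|\le2+RZ'.
\end{equation}

Next, split $[k]$ into $J_l$ sets $F_1,\dots,F_{J_l}$ of equal size. For the $Z$ indices $i$ with $t_i=\tau$, put $\Gamma_{i,j}:=[L]\times\{i\}\times F_j$. By \eqref{move}, a change of signs within one $\Gamma_{i,j}$ moves row $i$ by at most
\[
(2N/J_l)^{1/r}\theta\le2RJ_l^{-1/r}\le2m_l^{-1/p}.
\]
Making one such change in each of the $Z$ rows moves $x(\bt,\ve)$ by at most $2(Z/m_l)^{1/p}$. Hence $\Psi_\bt$ satisfies the hypothesis of Proposition \ref{hide} with $z=Z$, $J=J_l$ and $\alpha=3(1+Z/m_l)$.

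Inserting the conclusion of that proposition and \eqref{amp} into \eqref{palm}, we obtain
\begin{align*}
\|(I-P_l)\Delta_\tau\|_q^q
&\le12^q\,\E\Big(1+\frac Z{m_l}\Big)^{q+1}+4^q\frac{J_l}{m_l}\,\E(2+RZ')^q\\
&\le C+C\,\frac{J_l}{m_l}(2^LR\,m_{l+1})^q\le C.
\end{align*}
The second inequality uses \eqref{binom}, and the last one is \eqref{growth}.
\end{proof}

\begin{lemma}\label{middle}
There is $\tau\in\cT$ such that $\|(P_{\max\tau}-P_{\min\tau-1})\Delta_\tau\|_q\le6K$.
\end{lemma}
\begin{proof}
Let $\cE$ be the set of adjacent pairs of classes. Replacing the class of a row with an adjacent class removes at most two pieces and adds at most two. So it moves the row by at most $4\theta$. Doing this in $z$ rows moves $x(\bt,\ve)$ by at most $4(z/M)^{1/p}\le4(1+z/M)$. By \eqref{lip}, the function $\phi$ satisfies \eqref{hyp}.

Let $(g_\tau)$ be given by Proposition \ref{smooth}, and put $G_\tau:=g_\tau-g_\tau\circ\iota$. Using \eqref{twoside}, we see that
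\[
\|G_\tau-\Delta_\tau\|_q\le2K,\qquad\|G_\tau\|_q\le B,\qquad\|G_\tau-G_\sigma\|_q\le\delta\quad((\tau,\sigma)\in\cE).
\]
Proposition \ref{window}, with $Q_l:=P_l-P_{l-1}$, provides $\tau$ such that
\[
\|(P_{\max\tau}-P_{\min\tau-1})G_\tau\|_q\le2\delta N^{1/s}=4KM^{-1/q}N^{1/s}\le4K.
\]
Passing from $G_\tau$ to $\Delta_\tau$ adds at most $2K$.
\end{proof}

\subsection{Proof of Theorem \ref{main1}}

\begin{proof}[Proof of Theorem \ref{main1}]
Suppose first that $f$ satisfies \eqref{lip}. Take the class $\tau$ given by Lemma \ref{middle}. By \eqref{twoside} and Lemmas \ref{head} and \ref{tail},
\[
\rho_f(R)\le\|\Delta_\tau\|_q\le1+6K+C.
\]
The right-hand side depends only on $q$, and the number $R$ of Section \ref{param} can be made arbitrarily large. Since $\rho_f$ is nondecreasing, this bound holds for all $R>0$.

Now let $f$ be arbitrary and let $t>0$. If $\omega_f(t)=\infty$, there is nothing to prove, and if $\omega_f(t)=0$, then $f$ is constant. Otherwise, dividing segments into parts of length at most $1$ shows that $x\mapsto f(tx)/\omega_f(t)$ satisfies \eqref{lip}. This proves the inequality of the theorem.

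Letting $R\to\infty$ with $t=1$ excludes coarse embeddings. Letting $t\to0$ with $R=1$ excludes uniform embeddings.
\end{proof}

\begin{remark}\label{sharp}
Suppose that $p/r=q/s$ and $p\le q$, so that $r\le s$. Apply the map $\psi\colon\ell^r\to\ell^s$ of Lemma \ref{snow} to each row. Since $qr/s=p$, the resulting map $f\colon\ell^p(\ell^r)\to\ell^q(\ell^s)$ satisfies $\|f(x)-f(y)\|^q\simeq\|x-y\|^p$. It is both a coarse and a uniform embedding.
\end{remark}

\begin{proof}[Proof of Corollary \ref{cor1}]
The two spaces contain $\ell^p$ and $\ell^q$, respectively. Lemma \ref{known}(b), used in both directions, gives $p=q$. Theorem \ref{main1}, used in both directions, gives $p/r=q/s$. Hence $r=s$.
\end{proof}

\section{Embeddings of $L^p$ and of its subspaces}\label{S5}

In this section, $1\le q<\infty$ is arbitrary and $\tilde q:=\max\{q,2\}$. By Lemma \ref{snow}, a space that embeds coarsely or uniformly into $\ell^q$ does so into $\ell^{\tilde q}$, which is isometric to $\ell^{\tilde q}(\ell^{\tilde q})$. Theorem \ref{main1}, with both target exponents equal to $\tilde q$, therefore gives the following answer to Question~1.

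\begin{coro}\label{cor2}
If $1\le r<p<\infty$ and $1\le q<\infty$, then $\ell^p(\ell^r)$ embeds neither coarsely nor uniformly into $\ell^q$.
\end{coro}

\begin{proof}[Proof of Theorem \ref{main2}]
{\it (Sufficiency.)} If $p\le2$, then (1) and (2) hold by Lemma \ref{known}(a).

{\it (Necessity.)} The closed span of a sequence of independent standard Gaussian variables in $L^p$ is isometric to $\ell^2$. Also, $L^p$ is isometric to the $\ell^p$-sum of countably many copies of itself. Hence $L^p$ contains $\ell^p(\ell^2)$ isometrically. If $p>2$, Corollary \ref{cor2} with $r=2$ excludes both (1) and (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
We distinguish two cases.

{\bf Case 1.} Let $q\ge p$. By Lemma \ref{snow}, each of $\ell^p$ and $\ell^2$ admits a map into $\ell^q$ that is both a coarse and a uniform embedding. Their direct sum is such a map from $\ell^p\oplus\ell^2$ into $\ell^q\oplus\ell^q\cong\ell^q$. So (3) implies (1) and (2). If (3) fails, then $X$ contains an isomorphic copy of $\ell^p(\ell^2)$ by Lemma \ref{known}(d). Corollary \ref{cor2} then shows that (1) and (2) both fail.

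{\bf Case 2.} Let $q<p$. By Lemma \ref{known}(a), (3) implies (1) and (2). If (3) fails, then $X$ contains an isomorphic copy of $\ell^p$ by Lemma \ref{known}(c). Since $\tilde q<p$, Lemma \ref{known}(b) shows that $X$ embeds neither coarsely nor uniformly into $\ell^{\tilde q}$. The same is then true for $\ell^q$.
\end{proof}

\end{document}
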